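\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{step}{Step}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\newcommand{\js}[2]{\left(\frac{#1}{#2}\right)}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{The number of real zeros of Fekete polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a fundamental discriminant $d$, write $N_d$ for the number of real zeros of the Fekete polynomial $\sum_{0<n<|d|}\chi_d(n)x^n$. We prove that $N_d\ll_\eps|d|^{1/3+\eps}$ for every $d$. The best bound previously available for all $d$ was $O(|d|^{1/2})$, which uses only the size of the coefficients. We then show that $N_d\le(\log|d|)^{O(1)}$ for almost all $d$, and for almost all prime $|d|$. Earlier work gave $|d|^{1/4+o(1)}$ along a family not known to have positive density. Both results are unconditional. The proofs straighten the zeros and convert a cluster of zeros into a gap in the spectrum of $\chi_d$. Such a gap is excluded by an integrality argument in the first case and by a variance computation in the second.
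\end{abstract}
\maketitle
\tableofcontents

\section{Introduction and main results}
\subsection{Background}
Let $d\ne1$ be a fundamental discriminant, and let $\chi_d$ be the associated primitive real character of conductor $|d|$. The Fekete polynomial of $d$ is
\[
F_d(x):=\sum_{n=1}^{|d|-1}\chi_d(n)x^n .
\]
We study the number $N_d$ of its real zeros, counted with multiplicity. Interest in these zeros comes from the identity
\[
\Gamma(s)L(s,\chi_d)=\int_0^\infty\frac{F_d(e^{-z})}{1-e^{-|d|z}}\,z^{s-1}dz,\qquad \Re s>0,
\]
by which $L(s,\chi_d)$ has no positive zero if $F_d$ has no zero in $(0,1)$.

Fekete expected $F_d$ to be free of zeros in $(0,1)$, and P\'olya showed that this can fail; see \cite{KLM} for the history. Baker and Montgomery \cite{BM} proved that the number of zeros in $(0,1)$ exceeds any fixed bound for almost all $d$, and conjectured that its typical order is $\log\log|d|$. Conrey, Granville, Poonen, and Soundararajan \cite{CGPS} made a similar conjecture for prime $|d|$. Klurman, Lamzouri, and Munsch \cite{KLM} obtained the lower bound $\gg\log\log|d|/\log\log\log\log|d|$ for almost all positive $d$.

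Upper bounds have lagged far behind. Borwein, Erd\'elyi, and K\'os \cite{BEK} proved that a polynomial of degree $n$ has $O(\sqrt n)$ real zeros if its coefficients have modulus at most $1$ and its extreme coefficients have modulus $1$. This is sharp in that class, and it gives
\begin{equation}\label{e:BEK}
N_d\ll|d|^{1/2}.
\end{equation}
As noted in Erd\'elyi's survey \cite{Er} and in \cite[\S1.3]{KLM}, nothing better has been available for an individual Fekete polynomial. In \cite{KLM} the bound $N_d\le X^{1/4+o(1)}$ is proved for $X^{1-o(1)}$ of the discriminants $0<d\le X$, which leaves \eqref{e:BEK} unimproved even for a typical $d$. For the related problem of the real zeros of $L'(s,\chi_d)$, a nearly sharp upper bound is due to Lamzouri and Nath \cite{LN}. It does not bound $N_d$, since a Laplace transform can have far fewer sign changes than the original function.

In this paper we break the square-root barrier \eqref{e:BEK} for every $d$, and we replace the power of $|d|$ by a power of $\log|d|$ for almost every $d$.

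Our approach has a loose parallel in Nguyen's treatment of the real zeros of Gaussian polynomials \cite{Ng}, which builds on Bleher and Di \cite{BD}. There the zeros are \emph{straightened}: one passes to a coordinate in which the symmetries of the model are translations. Concentration is then read off from an exact variance formula. For $F_d$ the appropriate coordinate is $u$, where $x=\pm\exp(-e^{-u})$. Near $\pm1$ it is asymptotically an affine function of the coordinate used in \cite{Ng} for Kac polynomials, and the multiplicativity of $\chi_d$ acts through the translations $u\mapsto u+\log r$. Unlike the Gaussian models of \cite{Ng}, the family $\{F_d\}$ has no Kac--Rice formula. The link between zeros and averages is supplied instead by Lemma \ref{L:gap}: many zeros in a $u$-interval of bounded length force a long initial segment of $\chi_d$ to have almost no spectrum in a short arc.

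\subsection{Real zeros of an individual Fekete polynomial}
\begin{theorem}[Uniform bound]\label{T:all}
For every $\eps>0$ and every fundamental discriminant $d$,
\[
N_d\ll_\eps|d|^{1/3+\eps}.
\]
\end{theorem}

\begin{remark}
The proof makes two classical principles quantitative. The first is that an integer sequence with a spectral gap satisfies a linear recurrence, as in the P\'olya--Carlson theorem \cite{Ca}. We implement it with the small integer polynomials of Hilbert and Fekete \cite{Fe}. The second is that a multiplicative function satisfying a linear recurrence is essentially periodic, as in S\'ark\"ozy's theorem \cite{Sa}. Together they show that if $F_d$ has too many zeros, then $\chi_d$ is built, on a long interval, from a few characters of small conductor. This contradicts Burgess's bound.
\end{remark}

\subsection{Real zeros of a typical Fekete polynomial}
\begin{theorem}[Tail estimate]\label{T:tail}
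There is an absolute constant $C$ such that, for all $X\ge3$ and $K\ge1$, the number of fundamental discriminants with $|d|\le X$ and $N_d>K$ is
\[
\ll X(\log X)^CK^{-1/20}.
\]
\end{theorem}

Taking $K=(\log X)^{20(C+A)}$ and discarding $|d|\le\sqrt X$, we obtain the following.

\begin{corollary}[Polylogarithmic bound]\label{C:typ}
For each $A>0$ there is $B>0$ such that $N_d\le(\log|d|)^B$ for all but $O_A(X/(\log X)^A)$ fundamental discriminants $|d|\le X$. In particular, for almost all primes $p$, the polynomial $\sum_{n=1}^{p-1}\js np x^n$ has at most $(\log p)^{O(1)}$ real zeros.
\end{corollary}

\begin{remark}
The hardest zeros lie at distance about $|d|^{-1/2}$ from $\pm1$. There our variance is a fourth moment of character sums of length close to $|d|^{1/2}$. Heath-Brown's quadratic large sieve \cite{HB} loses a factor $X^\eps$, which is too much for Corollary \ref{C:typ}. We avoid this loss by Li's device of inflating the family with squares of primes \cite{Li}. Shen and Stucky \cite{SS} applied that device to the fourth moment of quadratic $L$-functions. Lemma \ref{L:fourth} is a crude estimate of the same kind, for which we claim no novelty; we prove it in the form that we need.
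\end{remark}

The constants $C$ and $B$ are effective, but we have not optimized them, and our results do not determine the exact typical order of $N_d$. It would also be interesting to know whether $N_d\ll_\eps|d|^\eps$ for every $d$.

\subsection{Organization of the paper and notational conventions}
Section \ref{S2} passes from zeros to spectral gaps. Section \ref{S3} proves Theorem \ref{T:all}. Section \ref{S4}, which is independent of Section \ref{S3}, contains the variance computation and the proof of Theorem \ref{T:tail}.

Throughout, $D=|d|$, $\chi=\chi_d$, $e(x)=e^{2\pi ix}$, $\tau$ is the divisor function, and $\varphi$ is Euler's function. The letters $c$ and $C$ stand for positive absolute constants that may change between occurrences. In Section \ref{S3}, implied constants may depend on $\eps$. For a finitely supported $h:\Z\to\mathbb C$ we put
\[
\|h\|_1=\sum_m|h(m)|,\qquad \hat h(\theta)=\sum_mh(m)e^{-im\theta},\qquad [h]_{\theta_0}=\sup_{\theta_0\le|\theta|\le\pi}|\hat h(\theta)|,
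\]
an empty supremum being $0$.

\section{Straightened zeros and spectral gaps}\label{S2}
\subsection{Windows}
We have $x^DF_d(1/x)=\chi(-1)F_d(x)$, and the zero at the origin is simple. It therefore suffices to count the zeros of $z\mapsto F_d(\pm e^{-z})$ in $[0,\infty)$. For even $d$ the polynomial $F_d$ is odd, so the minus sign is needed only for odd $d$. Fix the sign, and write $N(I)$ for the number of these zeros in $I\subset[0,\infty)$. A \emph{window} is an interval $[\delta/2,\delta]$ with $0<\delta\le1$. In the coordinate $u=-\log z$, all windows are translates of one another.

Set
\[
(a(n),\psi(n),Q)=\begin{cases}(\chi(n),\ \chi(n),\ D)&\text{for the plus sign},\\ ((-1)^n\chi(n),\ \chi(n)\mathbf 1_{2\nmid n},\ 2D)&\text{for the minus sign}.\end{cases}
\]
Then $a$ has period $Q$, and $\psi$ is a real character modulo $Q$ of conductor $D$. The function
\[
f(z):=\sum_{n\ge1}a(n)e^{-nz}=\frac{F_d(\pm e^{-z})}{1-(\pm e^{-z})^D}
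\]
satisfies $|f(z)|\le1/\Re z$ for $\Re z>0$. It continues meromorphically, with $f(-z)=-\chi(-1)f(z)$. Its poles are simple and lie among the points $2\pi im/Q$, $m\in\Z$, with residues
\begin{equation}\label{e:res}
\frac1Q\sum_{n\bmod Q}a(n)e(-mn/Q)=\kappa\,\psi(m),\qquad|\kappa|=D^{-1/2},
\end{equation}
where $\kappa$ does not depend on $m$. For the plus sign this is the usual Gauss sum identity. For the minus sign the sum vanishes when $m$ is even, and for odd $m$ it is twice the Gauss sum of $\chi$ at $(D-m)/2$.

The two ends of $[0,\infty)$ are handled by Jensen's formula.

\begin{lemma}\label{L:ends}
For $0<\delta\le1$, one has $N([0,\delta])\ll D\delta+\log D$ and $N([\delta,\infty))\ll\delta^{-1}\log(2/\delta)$.
\end{lemma}
\begin{proof}
The entire function $F_d(\pm e^{-z})$ is bounded by $De^{D|\Re z|}$. At $z_0=2\pi i/Q$ it is a Gauss sum of modulus $\sqrt D$. Jensen's formula on $|z-z_0|\le2(\delta+|z_0|)$ gives the first bound. The polynomial $F_d(x)/x$ equals $1$ at the origin and is $O(1/\delta)$ on $|x|\le e^{-\delta/2}$. Jensen's formula on this disc gives the second.
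\end{proof}

\subsection{Windows with many zeros}
\begin{lemma}[Spectral gap]\label{L:gap}
Suppose that the window $[\delta/2,\delta]$ contains at least $K\ge1$ zeros, and put $M=Q\delta/(2\pi)$.
\begin{enumerate}
\item If $y\ge2/\delta$, $h$ is supported in $[y,2y]$, and $h_1(n)=h(n)e^{n/y}$, then
\begin{equation}\label{e:gap1}
\sum_na(n)h(n)\ll ye^{-K/(8\delta y)}\|h\|_1+y\,[h_1]_\delta .
\end{equation}
\item If $M\ge1$ and $h$ is supported in $[-M/4,M/4]$, then
\begin{equation}\label{e:gap2}
\sum_m\psi(m)h(m)\ll De^{-K/512}\|h\|_1+M\,[h]_{K/(32M)} .
\end{equation}
\end{enumerate}
\end{lemma}
\begin{proof}
We first show that
\begin{equation}\label{e:bl}
|f(z)|\le\frac2{\Re z}\exp\Big(-\frac{K\Re z}{8\delta}\Big)\qquad\text{for }0<\Re z\le\delta/2,\ |\Im z|\le\delta .
\end{equation}
Let $\alpha=\Re z/2$. On the half-plane to the right of $\alpha$ we have $|f|\le1/\alpha$. The Blaschke factor of this half-plane at a zero $z_j\in[\delta/2,\delta]$ satisfies
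\[
\Big|\frac{z-z_j}{z+z_j-2\alpha}\Big|^2=1-\frac{4\alpha(z_j-\alpha)}{z_j^2+(\Im z)^2}\le1-\frac{\Re z}{4\delta}.
\]
Dividing $f$ by these factors preserves the bound $1/\alpha$, and \eqref{e:bl} follows. Now \eqref{e:gap1} is obtained by splitting the integral
\[
\sum_na(n)h(n)=\frac1{2\pi}\int_{-\pi}^\pi f(1/y-i\theta)\hat h_1(\theta)d\theta
\]
at $|\theta|=\delta$.

For the second part, let $g(\zeta)=\frac{2\pi}{Q\kappa}f(2\pi\zeta/Q)$. By \eqref{e:res}, its residue at $\zeta=im$ is $\psi(m)$. On the lines $\Re\zeta=\pm M/32$ we have $g\ll\sqrt D/M$. By \eqref{e:bl}, this improves to $g\ll e^{-K/256}\sqrt D/M$ where $|\Im\zeta|\le M$. For real $v,\theta$ with $|v|\le M/2$ and $|\theta|\le K/(32M)$, consider
\[
\Phi(\zeta)=\exp\big(K(\zeta-iv)^2/M^2+\zeta\theta\big).
\]
On the same lines, $|\Phi(\zeta)|\le\exp(K/512-K(\Im\zeta-v)^2/M^2)$. Since $g$ is periodic in $\Im\zeta$, the residue theorem applies to $g\Phi$ in the strip between them. It gives
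\begin{equation}\label{e:theta}
\sum_{m\in\Z}\psi(m)e^{-K(m-v)^2/M^2}e^{im\theta}\ll\sqrt D\,e^{K/512}\big(e^{-K/256}+e^{-K/4}\big)\ll\sqrt D\,e^{-K/512}.
\end{equation}
Put
\[
\omega(m)=\frac{\sqrt K}{\sqrt\pi M}\int_{-M/2}^{M/2}e^{-K(m-v)^2/M^2}dv,\qquad \Theta(\theta)=\sum_m\psi(m)\omega(m)e^{im\theta}.
\]
The function $\omega$ is unimodal, lies in $[0,1]$, and has integral $M$. Hence $\Theta\ll M$ everywhere. Integrating \eqref{e:theta} in $v$ and using $K\le D$, we get $\Theta(\theta)\ll De^{-K/512}$ for $|\theta|\le K/(32M)$. Finally, $|1-\omega(m)|\le e^{-K/16}$ for $|m|\le M/4$, so
\[
\sum_m\psi(m)h(m)=\frac1{2\pi}\int_{-\pi}^\pi\Theta(\theta)\hat h(\theta)d\theta+O(e^{-K/16}\|h\|_1).
\]
This proves \eqref{e:gap2}.
\end{proof}

\section{Linear recurrences and the uniform bound}\label{S3}
In this section $0<\eps<1/10$ is fixed and $D$ is large in terms of $\eps$. Let $\cP$ be the set of primes in $(D^\eps/2,D^\eps]$ that do not divide $Q$. Then $|\cP|\gg D^\eps/\log D$.

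\subsection{Auxiliary estimates}
We use three published results. The large sieve \cite[Theorem 7.13]{IK} gives
\begin{equation}\label{e:LS}
\sum_\xi\Big|\sum_{n\le x}\alpha_n\xi(n)\Big|^2\le(x+D^2)\sum_{n\le x}|\alpha_n|^2,
\end{equation}
where $\xi$ runs over the primitive characters of conductor at most $D$. If the points $\theta_j$ are $\eta$-separated modulo $1$, then Hilbert's inequality \cite[Theorem 1]{MV} gives
\begin{equation}\label{e:MV}
\sum_{m=1}^{n}\Big|\sum_jc_je(m\theta_j)\Big|^2=\big(n+O(1/\eta)\big)\sum_j|c_j|^2 .
\end{equation}
For a nonprincipal character $\xi$ to an arbitrary modulus $k$, and any $\eta>0$, Burgess \cite{Bu} proved
\begin{equation}\label{e:Bu}
\sum_{m\le x}\xi(m)\ll_\eta x^{2/3}k^{1/9+\eta}.
\end{equation}
The next two lemmas are standard. The first goes back to Hilbert and Fekete, and the second is Linnik's argument on the least nonresidue.

\begin{lemma}\label{L:HF}
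For $0<\theta_0\le1$ and $n\ge1$, there is a nonzero $R\in\Z[x]$ of degree at most $n$ such that
\[
|R(2\cos\theta)|\le2(n+1)\times\begin{cases}e^{-n\theta_0^2/8}&\text{if }\theta_0\le|\theta|\le\pi,\\ e^{Cn\theta_0}&\text{for all real }\theta.\end{cases}
\]
\end{lemma}
\begin{proof}
The interval $I=[-2,2\cos\theta_0]$ has length $4\rho$, where $\rho=\cos^2(\theta_0/2)\le e^{-\theta_0^2/4}$. Its monic Chebyshev polynomials $P_j$ satisfy $|P_j|\le2\rho^j$ on $I$. The change of basis from $(x^j)$ to $(P_j)$ is unitriangular. By Minkowski's theorem on linear forms, some nonzero $R=\sum_{j=0}^n\lambda_jP_j\in\Z[x]$ has $|\lambda_j|\le\rho^{n/2-j}$ for all $j$. This gives the first bound. Every point of $[-2,2]$ is within $\theta_0^2$ of $I$, so the second follows from Chebyshev's inequality for the growth of a polynomial outside an interval.
\end{proof}

\begin{lemma}\label{L:Lin}
For any $\sigma:\cP\to\{\pm1\}$, there are at most $(\log D)^{O(1)}$ primitive characters of conductor at most $D$ that agree with $\sigma$ on $\cP$.
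\end{lemma}
\begin{proof}
Let $j=\lceil2/\eps\rceil$, and apply \eqref{e:LS} to $(\sum_{r\in\cP}\sigma(r)\xi(r))^j$. We may take $x=D^{\eps j}\ge D^2$, and $\sum|\alpha_n|^2\le j!\,|\cP|^j$. Each character in question contributes $|\cP|^{2j}$. Their number is therefore at most $2\,j!\,(D^\eps/|\cP|)^j$.
\end{proof}

\subsection{Proof of Theorem \ref{T:all}}
Let $K=D^{1/3+\eps}$. By Lemma \ref{L:ends}, there are $O(K)$ zeros outside $[2\pi K/D,D^{-1/3}]$. This interval is covered by $O(\log D)$ windows with $2\pi K/D\le\delta\le D^{-1/3}$. As $\eps$ is arbitrary, it suffices to prove that each such window contains fewer than $K$ zeros.

Suppose that one of them contains at least $K$. Then \eqref{e:gap2} holds with $K\le M\le D^{2/3}$. Put $q=M/K$ and $\theta_0=1/(32q)$. Since $M/K^2\le D^{-2\eps}$,
\begin{equation}\label{e:q}
1\le q\le KD^{-2\eps}\qquad\text{and}\qquad q^2\le MD^{-2\eps}.
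\end{equation}
We reach a contradiction in four steps.

\begin{step}
Find a linear recurrence for $\psi$.
\end{step}
Take $R$ from Lemma \ref{L:HF} with $n=\lceil24\theta_0^{-2}\log D\rceil$, and let $\nu=\deg R\ll q^2\log D$. Write $R(2\cos\theta)=\sum_{|j|\le\nu}p_je^{ij\theta}$, so that $p_j\in\Z$ and $p_{\pm\nu}\ne0$. This function is at most $D^{-2}$ in modulus for $\theta_0\le|\theta|\le\pi$, and $\sum|p_j|\le e^{O(q\log D)}$. For $|m|\le M/4-\nu$, \eqref{e:gap2} and \eqref{e:q} give
\[
\sum_jp_j\psi(m+j)\ll De^{-K/512+O(q\log D)}+MD^{-2}=o(1).
\]
The left side is an integer, so it vanishes. In particular $\nu\ge1$. Running this recurrence in both directions, we obtain a sequence $b:\Z\to\mathbb Q$ that satisfies it everywhere and equals $\psi$ on $[-M/4,M/4]$. Hence
\[
b(m)=\sum_{\lambda\in\Omega}c_\lambda(m)\lambda^m,\qquad\sum_{\lambda\in\Omega}(1+\deg c_\lambda)\le2\nu,
\]
where $\Omega\subset\mathbb C\setminus\{0\}$ is nonempty and the $c_\lambda$ are nonzero polynomials.

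\begin{step}
Show that $b$ is periodic.
\end{step}
Let $r\in\cP$. The sequence $b(rm)-\psi(r)b(m)$ is an exponential polynomial of order at most $4\nu$. It vanishes for $|m|\le M/(4r)$, because $\psi$ is completely multiplicative. By \eqref{e:q} this range contains more than $4\nu$ consecutive integers, so the sequence vanishes identically.

The representation of an exponential polynomial is unique, and $\psi(r)=\pm1$. Thus $\Omega\subset\{\lambda^r:\lambda\in\Omega\}$. It follows that $\lambda\mapsto\lambda^r$ permutes $\Omega$ and that $c_\lambda(rm)=\psi(r)c_{\lambda^r}(m)$. Going around a cycle of length $j$, we find $\lambda^{r^j}=\lambda$ and $c_\lambda(r^jm)=\pm c_\lambda(m)$. So $\lambda$ is a root of unity of order prime to $r$, the polynomial $c_\lambda$ is constant, and
\begin{equation}\label{e:eq}
c_{\lambda^r}=\psi(r)c_\lambda\qquad(r\in\cP).
\end{equation}
Since $b$ is rational and periodic, $\Omega$ is stable under Galois conjugation. It thus consists of all primitive $\ell$th roots of unity for $\ell$ in some set $\cO$, and $\sum_{\ell\in\cO}\varphi(\ell)\le2\nu$. As $\ell\ll\varphi(\ell)\log D$ here,
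\begin{equation}\label{e:O}
\sum_{\ell\in\cO}\ell\ll q^2\log^2D=o(M)\qquad\text{and}\qquad|\cO|\ll q\log D .
\end{equation}

\begin{step}
Show that $\max\cO\le700q$.
\end{step}
Let $\ell=\max\cO$, and suppose that $\ell>700q$. For a polynomial $P(x)=\sum h(m)x^m$ of degree at most $M/4$, set
\[
\Lambda(P):=\sum_mh(m)\psi(m)=\sum_{\lambda\in\Omega}c_\lambda P(\lambda).
\]
For a primitive $\ell$th root of unity $\zeta$, let
\[
A(x)=\prod_{\ell'\in\cO,\ \ell'<\ell}(x^{\ell'}-1),\qquad B_\zeta(x)=\frac{x^\ell-1}{x-\zeta},\qquad\beta_\zeta=\Lambda(AB_\zeta).
\]
The degree of $AB_\zeta$ is $o(M)$ by \eqref{e:O}, and $AB_\zeta$ vanishes on $\Omega\setminus\{\zeta\}$. Hence $\beta_\zeta=\ell\zeta^{-1}A(\zeta)c_\zeta\ne0$. On the other hand, the first expression for $\Lambda$ shows that $\beta_\zeta$ is the value at $\zeta$ of a fixed integer polynomial. Therefore $\prod_\zeta|\beta_\zeta|\ge1$. With $E=\ell\,2^{|\cO|}$, the two expressions also give
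\begin{equation}\label{e:beta}
|\beta_\zeta|\le E\min(1,|c_\zeta|)\qquad\text{and}\qquad|c_\zeta|\le\ell^{|\cO|}|\beta_\zeta| .
\end{equation}

We next show that $c_{\zeta_0}$ is very small for $\zeta_0=e(1/\ell)$. Let $k=\lceil300q\rceil$, $J=\lfloor K/3000\rfloor$, and
\[
U(x)=\Big(\frac{1+x+\dots+x^{k-1}}k\Big)^J .
\]
Then $\deg U\le M/10$, and the coefficients of $U$ are nonnegative with sum $1$. For $\theta_0\le|\theta|\le\pi$ we have $|U(e^{i\theta})|\le(\pi/(k\theta_0))^J\le e^{-J}$. Since $k\le\ell/2$, we have $|U(\zeta_0)|\ge(2/\pi)^J\ge e^{-J/2}$. By \eqref{e:gap2},
\[
|\beta_{\zeta_0}U(\zeta_0)|=|\Lambda(AB_{\zeta_0}U)|\ll DEe^{-J}.
\]
Now $\log(DE\ell^{|\cO|})\ll q\log^2D=o(J)$, so \eqref{e:beta} yields $|c_{\zeta_0}|\le e^{-J/3}$.

By \eqref{e:eq}, the same bound holds for $c_{\zeta_0^g}$ whenever $g$ lies in the subgroup of $(\Z/\ell\Z)^\times$ generated by $\cP$. The index $i_0$ of this subgroup is the number of characters modulo $\ell$ that are trivial on $\cP$. Lemma \ref{L:Lin} gives $i_0\le(\log D)^{O(1)}$. From \eqref{e:beta} we obtain
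\[
0\le\frac1{\varphi(\ell)}\sum_\zeta\log|\beta_\zeta|\le\log E-\frac J{3i_0}.
\]
Thus $K\le q(\log D)^{O(1)}$, contrary to \eqref{e:q}.

\begin{step}
Compare $\psi$ with characters of small conductor.
\end{step}
Let $M_0=\lfloor M/4\rfloor$. By Step 3, the frequencies of $b$ are $(700q)^{-2}$-separated. Since $|b|\le1$ on $[1,M_0]$, \eqref{e:MV} and \eqref{e:q} give $\sum_\lambda|c_\lambda|^2\le2$. For $\ell\in\cO$ and $(v,\ell)=1$, expand $c_{e(v/\ell)}=\sum_{\xi\bmod\ell}\gamma_{\ell,\xi}\,\xi(v)$. Then
\begin{equation}\label{e:exp}
b(m)=\sum_{\ell\in\cO}\sum_{\xi\bmod\ell}\gamma_{\ell,\xi}\,\mathfrak g_\xi(m),\qquad\sum_{\ell,\xi}\varphi(\ell)|\gamma_{\ell,\xi}|^2\le2,
\end{equation}
where $\mathfrak g_\xi(m)=\sum_{v\bmod\ell}\xi(v)e(vm/\ell)$. By \eqref{e:eq}, $\gamma_{\ell,\xi}=0$ unless $\xi=\psi$ on $\cP$. By Lemma \ref{L:Lin}, the characters that occur are therefore induced by at most $(\log D)^{O(1)}$ primitive characters $\xi^*$.

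Let $\xi^*$ have conductor $k$, and write $\ell=kj$. Detecting the condition $(v,j)=1$ with the M\"obius function gives
\[
\mathfrak g_\xi(m)=\mathfrak g_{\xi^*}(1)\sum_{t\mid(m,j)}t\,\mu(j/t)\,\xi^*(j/t)\,\overline{\xi^*}(m/t),\qquad|\mathfrak g_{\xi^*}(1)|=\sqrt k .
\]
As $k\le700q<D$, the character $\psi\overline{\xi^*}$ modulo $Qk$ is nonprincipal. For $t\mid j$ we have $t\le700q/k$, so $M_0/t\gg kK$. Hence \eqref{e:Bu}, with $\eta=\eps/12$, gives
\[
\sum_{m\le M_0/t}\psi(m)\overline{\xi^*}(m)\ll\frac{M_0}t\,(kK)^{-1/3}(Dk)^{1/9+\eps/12}\ll\frac{M_0}tD^{-\eps/4}.
\]
Consequently $\sum_{m\le M_0}\psi(m)\mathfrak g_\xi(m)\ll\sqrt k\,\tau(j)M_0D^{-\eps/4}$. By \eqref{e:exp} and the Cauchy--Schwarz inequality,
\[
\sum_{m\le M_0}\psi(m)^2=\sum_{m\le M_0}\psi(m)b(m)\ll M_0D^{-\eps/4}\bigg(\sum_{\xi^*}\sum_{j\le700q}\frac{k\,\tau(j)^2}{\varphi(kj)}\bigg)^{1/2}\ll M_0D^{-\eps/5}.
\]
But the primes not dividing $Q$ already contribute $\gg M_0/\log D$ to the left side. This contradiction proves Theorem \ref{T:all}. \qed

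\begin{remark}
For prime $D$ and the plus sign, Steps 2--4 can be replaced by a parity argument. We may assume that the $p_j$ have no common factor. Since $\psi(m)$ is odd for $0<|m|<D$ and $\psi(0)=0$, the recurrence gives $\sum_jp_j\equiv p_{-m}\pmod2$ for $|m|\le\nu+1$, where $p_{\pm(\nu+1)}=0$. All the $p_j$ are then even, which is absurd.
\end{remark}

\section{Variance of the local energy}\label{S4}
In this section $X$ is large, $\cL=\log X$, and $\cL^{10}\le H\le X$. A quantity is \emph{negligible} if it is $O_A(X^{-A})$ for every $A$. Fix $w\ge0$ supported in $[1,2]$, with $\int w=1$ and $\|w^{(j)}\|_\infty\le C^{j+1}j!^2$ for all $j$. A multiple of $\exp(-1/((x-1)(2-x)))$ will do. Integration by parts gives, for real $v$ and $|\Re z|\le2$,
\begin{equation}\label{e:w}
\check w(v):=\int w(x)e^{-ivx}dx\ll e^{-c\sqrt{|v|}},\qquad\tilde w(z):=\int w(x)x^{z-1}dx\ll e^{-c\sqrt{|z|}}.
\end{equation}
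For $m\in\Z$ define
\[
S_m(y,s)=\sum_{n\text{ odd}}\js mn\frac{w(n/y)}{n^s},\qquad Z_m(y)=\frac1H\int w(t/H)\,|S_m(y,\tfrac12+it)|^2dt .
\]
We call $Z_m(y)$ the \emph{local energy}. We shall show that it is concentrated, and that this is incompatible with a window containing many zeros. Averages are taken over all integers:
\[
\langle F_m\rangle_Y:=\frac1Y\sum_{m\in\Z}e^{-\pi m^2/Y^2}F_m .
\]

\subsection{An exact formula}
For odd $n$, let $G_k(n)=\epsilon_n^{-1}\sum_{v\bmod n}\js vne(kv/n)$, where $\epsilon_n$ is $1$ or $i$ according as $n\equiv1$ or $3\pmod4$. By \cite[Lemma 2.3]{So}, $G_k$ is multiplicative and $G_0(n)=\varphi(n)\mathbf 1_{n=\square}$. Moreover, if $k\ne0$, $p^\alpha\|k$, and $\beta\ge1$, then
\begin{equation}\label{e:G}
G_k(p^\beta)=\begin{cases}\varphi(p^\beta)&\text{if }\beta\le\alpha\text{ is even},\\-p^\alpha&\text{if }\beta=\alpha+1\text{ is even},\\\js{kp^{-\alpha}}pp^{\alpha+1/2}&\text{if }\beta=\alpha+1\text{ is odd},\\0&\text{otherwise}.\end{cases}
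\end{equation}
Poisson summation gives the identity that takes the place of the Kac--Rice formula:
\begin{equation}\label{e:Poi}
\Big\langle\js mn\Big\rangle_Y=\frac1n\sum_{k\in\Z}G_k(n)e^{-\pi k^2Y^2/n^2}.
\end{equation}
For $n\equiv3\pmod 4$ both sides vanish by symmetry, which is why $\epsilon_n$ does not appear.

Let $\sigma_0=\frac12+\frac1\cL$ and $I_j=[H/2-j\cL^3,\,3H+j\cL^3]$. We use only $0\le j\le10\cL$, so that $I_j\subset[H/4,4H]$. Put
\[
\cM_j(Y)=\sup_{1\le Y_1\le Y}\ \sup_{|t|\in I_j}\ \frac1{Y_1}\sideset{}{^\flat}\sum_{|k|\le Y_1}|L(\sigma_0+it,\chi_k)|^4,
\]
where $\flat$ restricts $k$ to $1$ and the fundamental discriminants. For $Y<1$ put $\cM_j(Y)=0$.

\begin{lemma}\label{L:Poi}
Let $1/2\le y\le X^5$ and $1\le Y\le X^5$. Suppose that $|\Re s_l-\frac12|\le2/\cL$ and $|\Im s_l|\in I_j$ for $l=1,\dots,4$. Then
\[
\Big\langle\prod_{l=1}^4S_m(y,s_l)\Big\rangle_Y=T_0+O\Big(\cL^C\,\frac{y^2}Y\,\cM_{j+2}\Big(\frac{64\cL y^4}Y\Big)+\frac1X\Big),
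\]
where, with $n=n_1n_2n_3n_4$,
\[
T_0=\sum_{n\text{ an odd square}}\frac{\varphi(n)}n\prod_{l=1}^4\frac{w(n_l/y)}{n_l^{s_l}}\ll\cL^{10}.
\]
\end{lemma}
\begin{proof}
Expand the product and apply \eqref{e:Poi}. Let $T_k$ be the contribution of the frequency $k$. The bound for $T_0$ follows from $\sum_{r\le4y^2}\tau_4(r^2)/r\ll\cL^{10}$, where $\tau_4$ is the fourfold divisor function. Since $n\le16y^4$, the terms with $|k|>Y':=16\cL y^4/Y$ have a negligible sum.

Let $0<|k|\le Y'$, and put $V(x)=\sqrt x\,e^{-\pi x^2}$. Then $n^{-1/2}e^{-\pi k^2Y^2/n^2}=(|k|Y)^{-1/2}V(|k|Y/n)$, and the Mellin transform $\tilde V$ decays exponentially on the imaginary axis. Mellin inversion gives
\[
T_k=\frac{(|k|Y)^{-1/2}}{(2\pi i)^5}\int_{\Re z_0=0}\int_{\Re z_1=1}\!\!\cdots\int_{\Re z_4=1}\frac{\tilde V(z_0)}{(|k|Y)^{z_0}}\,\mathcal D_k(\alpha)\prod_{l=1}^4\tilde w(z_l)y^{z_l}\,dz,
\]
where $\alpha_l=s_l-\frac12+z_l-z_0$ and
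\[
\mathcal D_k(\alpha)=\sum_{n_1,\dots,n_4\text{ odd}}G_k(n_1n_2n_3n_4)\prod_{l=1}^4n_l^{-1-\alpha_l}.
\]
The series converges absolutely there, since $|G_k(n)|\le\sqrt{|k|n}$.

Write $4k=k_1k_2^2$, with $k_1$ equal to $1$ or a fundamental discriminant, and factor
\[
\mathcal D_k(\alpha)=\mathcal E_k(\alpha)\prod_{l=1}^4L(\tfrac12+\alpha_l,\chi_{k_1}).
\]
Suppose that all $\Re\alpha_l\ge1/\cL$. By \eqref{e:G}, the Euler factor of $\mathcal D_k$ at $p\nmid2k$ is $1+\chi_{k_1}(p)\sum_lp^{-1/2-\alpha_l}$, and at an odd $p\|k$ it is $1+O(p^{-1-2/\cL})$. Hence the factor of $\mathcal E_k$ at every $p\nmid2k_2$ is $1+O(p^{-1-2/\cL})$. At a prime with $p^v\|2k_2$, $v\ge1$, it is $O((v+1)^4)$. So $\mathcal E_k$ is holomorphic in this region and $\mathcal E_k\ll\cL^C\tau(k_2)^C$.

Truncate all five integrals at height $\cL^3$, and then move $z_1,\dots,z_4$ to the left until $\Re\alpha_l=1/\cL$. By \eqref{e:w} and the convexity bound, the errors are negligible. No pole is met, even when $k_1=1$, because $|\Im\alpha_l|\in I_{j+2}$. We bound the product of the four $L$-values by the sum of their fourth powers, and sum over $k$ inside the integrals. By partial summation in $k_1$, up to a negligible error,
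\[
\sum_{0<|k|\le Y'}|T_k|\ll\frac{\cL^C}{\sqrt Y}\sum_{k_2\ge1}\frac{\tau(k_2)^C}{k_2}\cdot\frac{\sqrt{Y'}}{k_2}\,\cM_{j+2}(4Y')\ll\cL^{C}\,\frac{y^2}Y\,\cM_{j+2}(4Y').\qedhere
\]
\end{proof}

\subsection{A fourth moment with logarithmic loss}
\begin{lemma}\label{L:fourth}
One has $\cM_2(X)\ll H\cL^C$.
\end{lemma}
\begin{proof}
Let $1\le Y_1\le X$, $|t|\in I_j$, $s=\sigma_0+it$, and $x=\sqrt{Y_1H}$. Let $k$ be $1$ or a fundamental discriminant, with $|k|\le Y_1$. We claim that, for every odd prime $p$,
\begin{equation}\label{e:afe}
|L(s,\chi_k)|\ll1+\cL\int_{1/2}^{y_0}\int_{-\cL^3}^{\cL^3}\big|S_{kp^2}\big(y,\tfrac12+\tfrac2\cL+i(t+v)\big)\big|\,dv\,\frac{dy}y,
\end{equation}
where $y_0$ is a large absolute constant times $x$.

Indeed, $2\pi iL(s,\chi_k)$ is the integral of $L(s+z,\chi_k)x^ze^{z^2/\cL^2}/z$ around the rectangle $|\Re z|\le2$, $|\Im z|\le\cL^3$. The horizontal sides are negligible. On the left side we use the functional equation $L(s+z,\chi_k)=\gamma(s+z)L(1-s-z,\chi_k)$. By Stirling's formula,
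\[
\gamma(s+z)\ll(Cx^2)^{-\Re z}\qquad\text{for }-\cL^2\le\Re z\le0,\ |\Im z|\le\cL^3.
\]
Expand the $L$-functions on the two vertical sides into Dirichlet series. Insert $1=c_w\int_0^\infty w(n/y)\,dy/y$, where $c_w$ is a constant, and split this integral at $y_0$.

The part $y>y_0$ involves only $n>y_0$. Moving the two sides to $\Re z=\pm\cL^2$, we see that it is at most $\cL^Ce^{\cL^2}\sum_{n>y_0}(Cx/n)^{\cL^2}$ up to negligible horizontal contributions. This is negligible for $y_0=10Cx$. In the part $y\le y_0$, move the sides to $\Re z=1/\cL$ and $\Re z=-3/\cL$. After a complex conjugation in the second integral, we obtain \eqref{e:afe} with $S_{kp^2}(y,s')$ replaced by
\[
\sum_{n\ge1}\frac{\chi_k(n)w(n/y)}{n^{s'}}=\sum_{r=2^\alpha p^\beta}\frac{\chi_k(r)}{r^{s'}}\,S_{kp^2}(y/r,s').
\]
The measure $dy/y$ is invariant under dilations, $S_m(y,s')=0$ for $y<1/2$, and $\sum_rr^{-1/2}\ll1$. This proves \eqref{e:afe}.

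Following Li \cite{Li}, we now average over $p$. Let $2\le P\le X^2$ and $Y=Y_1P^2$. Raise \eqref{e:afe} to the fourth power, apply H\"older's inequality, and sum over $k$ and over the $\gg P/\cL$ primes $p\in(P,2P]$. The integers $kp^2$ are distinct and have modulus at most $4Y$. By positivity, the sum of $|S_{kp^2}|^4$ over them is $\ll Y\langle|S_m|^4\rangle_Y$. Lemma \ref{L:Poi} therefore gives, with an absolute constant $C_1\ge1$,
\[
\frac1{Y_1}\sideset{}{^\flat}\sum_{|k|\le Y_1}|L(s,\chi_k)|^4\le\cL^{C_1}\bigg(P+\frac HP\,\cM_{j+3}\Big(\frac{\cL^{C_1}H^2Y_1}{P^2}\Big)\bigg).
\]
Choosing $P=2H\cL^{C_1}$, we find that
\[
\cM_j(Y_0)\le2H\cL^{2C_1}+\tfrac12\cM_{j+3}(Y_0/2)\qquad(Y_0\le X).
\]
Start from $j=2$ and $Y_0=X$. After at most $2\cL$ iterations the last term vanishes, and the lemma follows.
\end{proof}

\subsection{The variance estimate}
Expanding the square in the definition of the local energy gives
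\begin{equation}\label{e:Z}
Z_m(y)=\sum_{n_1,n_2\text{ odd}}\js m{n_1n_2}\frac{w(n_1/y)w(n_2/y)}{\sqrt{n_1n_2}}\,\check w\Big(H\log\frac{n_1}{n_2}\Big).
\end{equation}
The terms with $n_1=n_2$ add up to $\Delta_m(y):=\sum_{(n,2m)=1}w(n/y)^2/n$. The counting argument below, which shows that the other terms are small on average, is in the spirit of \cite{CS}.

\begin{lemma}\label{L:var}
If $H\le y\le\sqrt X/H$, then $\big\langle(Z_m(y)-\Delta_m(y))^2\big\rangle_X\ll\cL^CH^{-1/4}$.
\end{lemma}
\begin{proof}
In each of $\langle Z_m^2\rangle_X$, $\langle Z_m\Delta_m\rangle_X$, and $\langle\Delta_m^2\rangle_X$, we replace every average $\langle(\frac mn)\rangle_X$ by $\mathbf 1_{n=\square}\varphi(n)/n$. In the first, the error is $O(\cL^CHy^2/X)$ by Lemmas \ref{L:Poi} and \ref{L:fourth}. In the other two, $n=n_1n_2n_3^2$ with $n_l\in[y,2y]$. Remove the condition $(m,n_3)=1$ by M\"obius inversion. Then use the P\'olya--Vinogradov inequality if $n_1n_2$ is not a square, and M\"obius inversion once more if it is. Each average is replaced with error $O(\tau(n_3)y\cL/X)$, and the total error is $O(\cL^2y^2/X)$. All these errors are $O(\cL^C/H)$.

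The main terms combine into a sum over the quadruples with $n_1\ne n_2$, $n_3\ne n_4$, and $n_1n_2n_3n_4=\square$. Put $\eta=\cL^3/H$, and call $(n_1,n_2)$ \emph{close} if $0<|\log(n_1/n_2)|\le\eta$. By \eqref{e:w}, the quadruples in which $(n_1,n_2)$ is not close are negligible. It remains to show that
\begin{equation}\label{e:count}
\#\{(n_l)\in[y,2y]^4:\ (n_1,n_2)\text{ close},\ n_1n_2n_3n_4=\square\}\ll\eta^{1/4}y^2\cL^8 .
\end{equation}

For $n=kj^2$ with $k$ squarefree, let $\rho(n)=\tau(k)/\sqrt k$. If $n_1n_2$ has squarefree part $k$, the number of choices for $(n_3,n_4)$ is at most
\[
\sum_{j\le2y/\sqrt k}\tau(kj^2)\ll y\cL^2\rho(n_1n_2).
\]
Write $(n_1,n_2)=(gu,gv)$ with $u,v$ coprime. Then $(u,v)$ is close, so $u\gg1/\eta$. There are at most $2y/u$ choices for $g$, and $\rho(n_1n_2)=\rho(u)\rho(v)$. Since $\sum_{u\le2y}\rho(u)/\sqrt u\ll\cL^3$, the estimate \eqref{e:count} follows once we prove
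\begin{equation}\label{e:short}
\sum_{|\log(v/u)|\le\eta}\rho(v)\ll\eta^{1/4}\sqrt u\,\cL^3\qquad(1/\eta\ll u\le2y).
\end{equation}

Write $v=kj^2$, and consider first the terms with $j\ge\eta^{-1/4}$. Each $k$ that occurs has $\sqrt{u/k}\gg\eta^{-1/4}$. It therefore occurs with $\ll\eta\sqrt{u/k}+1\ll\eta^{1/4}\sqrt{u/k}$ values of $j$. These terms contribute $\ll\eta^{1/4}\sqrt u\sum_{k\le2u}\tau(k)/k\ll\eta^{1/4}\sqrt u\,\cL^2$.

For a fixed $j<\eta^{-1/4}$ we have $k\asymp u/j^2\gg\eta^{-1/2}$. So $k$ takes $\ll\eta u/j^2+1\ll\eta^{1/2}u/j^2$ values. By the Cauchy--Schwarz inequality and $\sum_{k\le x}\tau(k)^2\ll x\log^3(2x)$, they contribute $\ll\eta^{1/4}\sqrt u\,\cL^{3/2}/j$. Summing over $j$ proves \eqref{e:short}.
\end{proof}

\subsection{Proof of Theorem \ref{T:tail}}
Let $\cL^{50}\le K\le X$ and $H=K^{1/5}$. We prove the following assertion: for all but $O(X\cL^CK^{-1/20})$ fundamental discriminants with $X/2<D\le X$, and for both signs, every window with $\delta=2^{-i}\in[K/X,1]$ contains fewer than $K$ zeros.

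For such $d$, Lemma \ref{L:ends} gives $N_d\ll K\cL$. The theorem follows on replacing $K$ by $cK/\cL$, summing over dyadic ranges of $D$, and enlarging $C$. It is trivial for the remaining values of $K$.

To each $\delta$ we attach the length
\[
y=\begin{cases}2C_0H/\delta&\text{if }\delta\ge\sqrt{K/X},\\32C_0HX\delta/K&\text{if }\delta<\sqrt{K/X},\end{cases}
\]
where $C_0\ge2$ is an absolute constant chosen below. This length does not depend on $d$. In both cases $2H\le y\le32C_0H\sqrt{X/K}\le\sqrt X/H$.

Discard those $d$ for which $\tau(D)>\sqrt H$. Discard also those for which $|Z_d(y')-\Delta_d(y')|>\cL^{-2}$ for some $\delta$ and some $y'\in\{y,y/2\}$. By Markov's inequality and Lemma \ref{L:var}, we have discarded $O(X\cL^CH^{-1/4})$ discriminants. M\"obius inversion gives
\[
\Delta_d(y')=\frac{\varphi(2D)}{2D}\int w(x)^2\frac{dx}x+O\Big(\frac{\tau(D)}{y'}\Big),
\]
and $\varphi(2D)/(2D)\gg1/\cL$. Thus every remaining $d$ satisfies, for every $\delta$,
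\begin{equation}\label{e:conc}
Z_d(y)=(1+o(1))Z_d(y/2)\gg1/\cL .
\end{equation}

Suppose that, for one of these $d$, the window $[\delta/2,\delta]$ contains at least $K$ zeros. Let $s=\frac12+it$ with $H\le t\le2H$, let $y'\in\{y,y/2\}$, and put
\[
h(x)=x^{-s}w(x/y'),\qquad h_1(x)=h(x)e^{x/y'}.
\]
For $j=\lfloor\cL^2\rfloor$ we have $j^2\le H$, so by Leibniz's rule the $j$th derivatives of $h$ and $h_1$ are bounded by $(CH/y')^j$. Summing by parts $j$ times, we see that $[h]_{C_0H/y'}$ and $[h_1]_{C_0H/y'}$ are negligible when $C_0$ is large enough. We now apply Lemma \ref{L:gap}.
\begin{enumerate}
\item If $\delta\ge\sqrt{K/X}$, then $y'\ge2/\delta$, $C_0H/y'\le\delta$, and $K/(8\delta y')\ge\cL^2$. By \eqref{e:gap1}, $A(y'):=\sum a(n)h(n)$ is negligible.
\item If $\delta<\sqrt{K/X}$, we use $X\delta/(4\pi)\le M\le X\delta/\pi$. It gives $2y'\le M/4$ and $C_0H/y'\le K/(32M)$. By \eqref{e:gap2}, $A(y'):=\sum\psi(n)h(n)$ is negligible.
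\end{enumerate}

For the plus sign, in either case,
\[
S_d(y,s)=A(y)-\chi(2)2^{-s}A(y/2).
\]
For the minus sign we have $S_d(y,s)=A(y)$ in case (2), while in case (1)
\[
S_d(y,s)-\chi(2)2^{1-s}S_d(y/2,s)=-A(y)+\chi(2)2^{-s}A(y/2),\qquad\chi(2)=\pm1 .
\]
These identities hold for all $t\in[H,2H]$, and $|2^{1-s}|^2=2$. Hence either $Z_d(y)$ or $Z_d(y)-2Z_d(y/2)$ is negligible. Both possibilities contradict \eqref{e:conc}, and Theorem \ref{T:tail} is proved. \qed

\end{document}
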